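\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}

\def\ZZ{{\mathbb Z}}
\def\EE{{\mathbb E}}
\def\om{\omega}
\def\La{\Lambda}
\def\Ga{\Gamma}
\def\De{\Delta}
\def\pd{\partial}
\def\pc{p_{\mathrm c}}
\def\cov{\mathrm{cov}}
\def\lra{\leftrightarrow}
\def\nlra{\nleftrightarrow}
\def\sm{\setminus}
\def\av{\overline\phi}

\title{Submodularity and exponential mixing\\
for random-cluster measures with $1\le q\le 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the random-cluster model on $\ZZ^d$ with $1\le q\le 2$, the influence
of the boundary condition decays exponentially at every non-critical
value of $p$. It follows that the model has exactly one phase transition,
in that the pressure and the percolation probability are analytic away
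from $\pc$. In the supercritical phase with $d\ge3$, this was known only
for percolation and for the Ising model. The proof uses the fact that the
probability of connection to a wired set is a submodular function of
that set. It applies also to models with random couplings, including the
dilute Ising model, whenever these percolate in slabs.
\end{abstract}

\section{Introduction}
The influence theorem for monotonic measures was proved by Graham and
Grimmett \cite{GG} with a view to the phase transition of the
random-cluster model. The problem left open there, to identify the
critical point of the square lattice, was solved in \cite{BDC}, and
exponential decay throughout the subcritical phase was later proved in
all dimensions, \cite{DRT}. Much less is known above the critical point
in three and more dimensions, where one has still to exclude further
phase transitions.

Let $G=(V,E)$ be a finite graph with edge-weights $w_e\in[0,\infty)$, and
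let $q\ge1$. The \emph{random-cluster measure} on $\{0,1\}^E$ is given by
\begin{equation}\label{rc}
\phi_G(\om)=\frac1Z\Bigl\{\prod_{e\in E}w_e^{\om(e)}\Bigr\}q^{k(\om)},
\end{equation}
where $k(\om)$ is the number of open clusters. For $A\subseteq V$, we
write $\phi_G^A$ for the measure obtained by \emph{wiring} $A$, that is,
by counting all clusters that meet $A$ as one. We abbreviate the
probability that $e$ is open to $\phi(e)$. The model with parameter
$p\in(0,1)$ is the case $w_e\equiv p/(1-p)$.

Let $\La_n=[-n,n]^d$, viewed as a subgraph of $\ZZ^d$, and let
$\pd\La_n=\La_n\sm\La_{n-1}$. The free and wired measures
$\phi_n^0=\phi_{\La_n}$ and $\phi_n^1=\phi_{\La_n}^{\pd\La_n}$ have weak
limits $\phi^0$ and $\phi^1$. The percolation probability is
$\theta(p)=\phi^1(0\lra\infty)$, and $\pc=\sup\{p:\theta(p)=0\}$. The
model is called \emph{exponentially mixing} if there exist $C,c>0$ such
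that, for every edge $e$ incident to the origin,
\begin{equation}\label{mix}
\phi_n^1(e)-\phi_n^0(e)\le Ce^{-cn},\qquad n\ge1.
\end{equation}

It is conjectured that \eqref{mix} holds whenever $p\ne\pc$; see
\cite{DG,DGR}. This contains the older conjecture that $\phi^0=\phi^1$
for $p\ne\pc$, an equality known for general $q$ outside a countable set
of values of $p$, see \cite{G}. Inequality \eqref{mix} holds for $p<\pc$
by \cite{DRT}, and hence by duality for all $p\ne\pc$ when $d=2$. When
$d\ge3$, the whole supercritical phase has been treated only in the
trivial case $q=1$ and in the Ising case $q=2$. The latter is a theorem
of Duminil-Copin, Goswami, and Raoufi \cite{DGR}, of which a further
proof appears in \cite{GPPS}. Both proofs use random currents, which are
special to $q=2$. For $1<q<2$, Wu and Yang \cite{WY} have shown recently
that $\theta(\pc)=0$.

Our purpose is to prove the conjecture for the entire interval
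$1\le q\le2$.

\begin{thm}[Exponential mixing]\label{main}
Let $d\ge2$ and $1\le q\le2$. The random-cluster model on $\ZZ^d$ is
exponentially mixing for every $p\in(0,1)$ with $p\ne\pc$.
\end{thm}

The difficulty lies in the distinction, stressed in \cite{GG}, between
absolute and conditional influence. Geometric arguments can show that a
distant edge is rarely pivotal. Its conditional influence may
nevertheless be passed on through many small clusters in succession, and
the geometry alone does not control the total.

We show in Section \ref{sec:sub} that, for $q\le2$, the probability of
connection to a wired set $A$ is submodular in $A$. This is a
random-cluster form of the GHS inequality, \cite{GHS}. It has the
following consequence. If a random part of the boundary is wired, and
each boundary vertex belongs to this part with probability at least
$\alpha$, then one gains at least a fraction $\alpha$ of the effect of
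wiring the whole boundary. No independence is needed. Thus each
well-connected shell added to a domain reduces the influence of the
boundary by a fixed factor. This contraction theorem is valid for all
finite graphs, and is the subject of Section \ref{sec:con}.

In Section \ref{sec:mix}, two applications of the contraction theorem show
that percolation in slabs implies exponential mixing. The argument
allows the weights to be random, and when $q=2$ it gives a proof of the
theorem of \cite{DGR} without random currents.

Percolation in slabs is verified for $1<q<2$ and $p>\pc$ in Section
\ref{sec:slab}, where we use an inequality of \cite{WY}. The proof of
Theorem \ref{main} is completed in Section \ref{sec:phase}, and its
consequences for the phase diagram are given there. Submodularity fails
when $q>2$, and we prove nothing about that case.

\section{Submodularity}\label{sec:sub}
We begin by recalling some standard facts, see \cite[Chapters 3, 4]{G}.
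The measure $\phi_G^A$ is monotonic, and therefore satisfies the FKG
inequality. Given the states of some edges, the others have the
random-cluster law with the induced wiring. The measure increases
stochastically when weights are increased, edges are added, or more
vertices are wired. We refer to these facts collectively as
\emph{comparison}.

\emph{We assume until the end of Section \ref{sec:mix} that $1<q\le2$.}
Fix a finite graph $G=(V,E)$ without loops and a vertex $s$, and let
\[
m(A)=\phi_G^A(s\lra A),\qquad A\subseteq V,
\]
so that $m(\varnothing)=0$. By comparison, $m$ is non-decreasing.

\begin{thm}[Submodularity]\label{sub}
For $A\subseteq B\subseteq V$ and $x\in V$,
\[
m(A\cup\{x\})-m(A)\ge m(B\cup\{x\})-m(B).
\]
\end{thm}

The proof uses a colouring of the clusters, as in \cite{BGJ,CM}. We shall
induct on the graph, replacing the edges at a vertex by fields at its
neighbours. This device is used for other inequalities in \cite{DSS,WY}.

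Let $r=q-1\in(0,1]$. For $a,b\in[0,\infty)^V$, write
$a(K)=\sum_{v\in K}a_v$, and similarly for $b$. Choose a configuration
$\om$, together with a labelling of its clusters as \emph{active} or
\emph{inactive}, with probability proportional to
\[
\prod_{e}w_e^{\om(e)}\prod_{K\text{ active}}e^{a(K)}
\prod_{K\text{ inactive}}\bigl(e^{b(K)}+q-2\bigr).
\]
Let $X_v$ be the indicator that $v$ lies in an active cluster, and let
$\mu_{a,b}=\mu^G_{a,b}$ be the law of $(X_v:v\in V)$. Covariance under this
law is denoted by $\cov_{a,b}$. We make three notes about these measures.

\smallskip
(1) Add two vertices $g,g'$, joined to each $v$ by edges of respective
weights $e^{a_v}-1$ and $e^{b_v}-1$. Let $P$ be the random-cluster measure
on the enlarged graph with $\{g,g'\}$ wired. Declare each cluster that
avoids $\{g,g'\}$ to be active with probability $1/q$, independently of
the others. By summing over the new edges, we find that
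$\mu_{a+b,0}$ arises from $P$ on declaring the clusters of both $g$ and
$g'$ active. Likewise, $\mu_{a,b}$ arises from
$P(\,\cdot\mid g\nlra g')$ on declaring the cluster of $g$ active and that
of $g'$ inactive. Since $\{g\nlra g'\}$ is decreasing,
\begin{equation}\label{means}
\mu_{a,b}(X_v)\le\frac1q+\frac rq\,P\bigl(v\lra\{g,g'\}\bigr)
=\mu_{a+b,0}(X_v).
\end{equation}
In particular, $\mu_{a+b,0}(X_v)\ge1/q\ge\frac12$.

\smallskip
(2) For $v\in V$, let $J_u=\sum_{e=uv}\log(1+w_e)$. As laws of
$(X_u:u\ne v)$,
\begin{equation}\label{cond}
\mu^G_{a,b}(\,\cdot\mid X_v=1)=\mu^{G-v}_{a+J,\,b},\qquad
\mu^G_{a,0}(\,\cdot\mid X_v=0)=\mu^{G-v}_{a,\,J}.
\end{equation}
To see this, sum over the states of the edges at $v$. In the first case,
the weight of each active cluster $K$ of $G-v$ is multiplied by
$e^{J(K)}$. In the second, an inactive cluster $K$ of $G-v$ contributes
$r$ if it is not joined to $v$ and $e^{J(K)}-1$ if it is, making
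$e^{J(K)}+q-2$ in all.

\smallskip
(3) Let $\pi=\mu_{a,b}(X_v)$ and $U_{yz}=\cov_{a,b}(X_y,X_z)$, and let
$U'_{yz}$ be the same covariance conditional on $X_v=1$. The derivative of
$U_{yz}$ with respect to $a_v$ is the third cumulant of $X_v,X_y,X_z$.
Conditioning on $X_v=1$ shifts the mean of $X_y$ by $U_{vy}/\pi$, and
therefore
\begin{equation}\label{cum}
\frac{\pd U_{yz}}{\pd a_v}=\pi(U'_{yz}-U_{yz})+\frac{U_{vy}U_{vz}}\pi .
\end{equation}
The vertices $v,y,z$ need not be distinct.

\begin{lem}\label{covlem}
For all $G$, all $a,b\in[0,\infty)^V$, and all $y,z\in V$,
\[
\cov_{a,b}(X_y,X_z)\ge\cov_{a+b,0}(X_y,X_z)\ge0.
\]
\end{lem}

\begin{proof}
Suppose first that $a=0$. Let $F_y$ be the indicator of
$\{y\nlra\{g,g'\}\}$ in note (1). Under $\mu_{0,b}$, the variable $X_y$
equals $F_y$ times a coin of mean $u=1/q$ attached to the cluster of $y$.
Under $\mu_{b,0}$, the same is true of $1-X_y$ with $u=r/q$. In either
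case the covariance equals
\[
u^2\,\cov_P(F_y,F_z)+u(1-u)\,P(y\lra z,\ F_y=1).
\]
The factor $u(1-u)$ is the same in the two cases, $\cov_P(F_y,F_z)\ge0$ by
the FKG inequality, and $r\le1$. This proves the lemma when $a=0$, and it
proves the second inequality in general.

We prove the first inequality by induction on $|V|$, there being nothing
to prove when $V$ is empty. For $0\le t\le1$, let
\[
U_{yz}=\cov_{ta,b}(X_y,X_z),\qquad C_{yz}=\cov_{ta+b,0}(X_y,X_z),\qquad
Q_{yz}=U_{yz}-C_{yz}.
\]
Fix $v$, and let $\pi_-$ and $\pi_+$ be the means of $X_v$ under these two
measures. By \eqref{means}, $\pi_-\le\pi_+$. We use one prime to denote
conditioning on $X_v=1$, and two primes for $X_v=0$. By \eqref{cond} and
the induction hypothesis,
\[
U'_{yz}\ge C'_{yz},\qquad C''_{yz}\ge C'_{yz};
\]
all three quantities vanish if $v\in\{y,z\}$. On decomposing $C_{yz}$
according to the value of $X_v$, we obtain
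\begin{align}
C_{yz}&=\pi_+C'_{yz}+(1-\pi_+)C''_{yz}+\frac{C_{vy}C_{vz}}{\pi_+(1-\pi_+)}
\nonumber\\
&\ge C'_{yz}+\frac{C_{vy}C_{vz}}{\pi_+(1-\pi_+)}.\label{total}
\end{align}
In particular, $C_{yz}\ge C'_{yz}$. By \eqref{cum},
$dQ_{yz}/dt=\sum_va_vT_v$, where
\begin{align*}
T_v&=\pi_-(U'_{yz}-C'_{yz})-\pi_-Q_{yz}+(\pi_+-\pi_-)(C_{yz}-C'_{yz})
+\frac{U_{vy}U_{vz}}{\pi_-}-\frac{C_{vy}C_{vz}}{\pi_+}\\
&\ge-\pi_-Q_{yz}+\frac{C_{vy}Q_{vz}+C_{vz}Q_{vy}+Q_{vy}Q_{vz}}{\pi_-}.
\end{align*}
Let $M(t)=\max_{y,z}\max\{-Q_{yz},0\}$. Since $0\le C_{yz}\le1$ and
$|Q_{yz}|\le1$, we have $T_v\ge-3M/\pi_-$ whenever $Q_{yz}\le0$. Now
$\pi_-$ is bounded away from $0$ for $t\in[0,1]$, and $M(0)=0$ by the first
paragraph. Hence $M(t)\le\gamma\int_0^tM(u)\,du$ for some $\gamma<\infty$,
and $M\equiv0$ by Gronwall's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sub}]
Let $f(a)=\mu_{a,0}(X_s)$, $C_{yz}=\cov_{a,0}(X_y,X_z)$, and
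$\pi=\mu_{a,0}(X_v)$. By Lemma \ref{covlem}, inequality \eqref{total} is
valid on every graph. We substitute it into \eqref{cum} to find that
\begin{equation}\label{ghs}
\frac{\pd^2f}{\pd a_v\,\pd a_x}=\frac{\pd C_{sx}}{\pd a_v}
\le C_{vs}C_{vx}\Bigl(\frac1\pi-\frac1{1-\pi}\Bigr)\le0,
\end{equation}
since $\pi\ge\frac12$. Therefore $A\mapsto f(t1_A)$ is submodular for each
$t>0$. By note (1), $f(t1_A)\to\{1+r\,m(A)\}/q$ as $t\to\infty$, and the
claim follows.
\end{proof}

For a graph with a single vertex, $f(a)=e^a/(e^a+q-1)$. This is strictly
convex near $a=0$ when $q>2$, so the range of $q$ in \eqref{ghs} cannot be
extended.

\section{Contraction theorem}\label{sec:con}
In this section and the next, the weights $w_e$ are allowed to be
independent random variables, and $\av$ denotes the average of $\phi$ over
the weights. Constant weights are a special case. The probability of an
increasing event is non-decreasing in the weights, and so, by the
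inequalities of Harris and FKG, the averaged measures are positively
associated.

Let $G=(V,E)$ be finite. For $W\subseteq V$, let $G[W]$ be the induced
subgraph, and let $\pd W$ be the set of vertices of $W$ having a neighbour
in $V\sm W$. Consider sets
\[
V_0\subseteq V_1\subseteq\dots\subseteq V_J\subseteq V,\qquad
\varnothing\ne\Ga\subseteq\De\subseteq V,
\]
such that $\De\sm\Ga$ is disjoint from $V_{J-1}$. For $0\le i<J$, the
\emph{shell} $H_i$ is the graph obtained from $G[V_{i+1}]$ by deleting the
edges of $G[V_i]$. Let $\alpha\in(0,1)$. We call $H_i$
\emph{$\alpha$-useful} if there exists $g_i\in\Ga\cap V_{i+1}$ such that
\[
\av_{H_i}(x\lra g_i)\ge\alpha\qquad\text{for all }x\in\pd V_i.
\]

\begin{thm}[Contraction]\label{con}
Suppose that at least $N$ of the shells are $\alpha$-useful. For every
vertex $s$ and edge $e$ of $G[V_0]$,
\begin{align}
\av_G^{\De}(s\lra\De)-\av_G^{\Ga}(s\lra\Ga)&\le(1-\alpha)^N,\label{con1}\\
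\av_G^{\De}(e)-\av_G^{\Ga}(e)&\le2(1-\alpha)^N.\label{con2}
\end{align}
\end{thm}

The hypothesis concerns only two-point functions of free measures on the
separate shells. The use of the GHS inequality to prove uniqueness goes
back to Preston \cite{Pre}, who considered positive external fields. The
elementary inequality \eqref{greedy} below is familiar in the theory of
submodular functions, see \cite{Sha}.

\begin{proof}
Fix the weights for the moment. For $A\subseteq V_i$, let
$m_i(A)=\phi^A_{G[V_i]}(s\lra A)$, and write
\[
\Ga_i=\Ga\cap V_i,\qquad u_i=m_i(\Ga_i),\qquad u=\phi_G^\De(s\lra\De).
\]
By comparison, $u_0\le u_1\le\dots\le u_J\le\phi_G^\Ga(s\lra\Ga)\le u$. For
$i<J$, every path from $s$ to $\De$ meets $\Ga_i\cup\pd V_i$ before leaving
$V_i$, so that
\begin{equation}\label{upper}
u\le m_i(\Ga_i\cup\pd V_i).
\end{equation}

Let $H_i$ be $\alpha$-useful. List $\pd V_i$ as $x_1,x_2,\dots,x_l$, and let
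\[
\delta_k=m_i\bigl(\Ga_i\cup\{x_1,\dots,x_k\}\bigr)
-m_i\bigl(\Ga_i\cup\{x_1,\dots,x_{k-1}\}\bigr)\ge0 .
\]
By \eqref{upper}, $\sum_k\delta_k\ge u-u_i$. If $A\subseteq\pd V_i$, we may
add its members to $\Ga_i$ in order and apply Theorem \ref{sub} to $G[V_i]$
at each step, obtaining
\begin{equation}\label{greedy}
m_i(\Ga_i\cup A)\ge u_i+\sum_{k:\,x_k\in A}\delta_k .
\end{equation}

Now sample from the measure on $G[V_{i+1}]$ with $\Ga_{i+1}$ wired, and
reveal the edges of $H_i$. Their law dominates $\phi_{H_i}$. Let $A$ be the
set of vertices of $\pd V_i$ joined to $g_i$ in $H_i$. Every vertex of
$\Ga_i\cup A$ is connected to $\Ga_{i+1}$, and this set is wired in the
conditional measure on $G[V_i]$. By comparison, the conditional
probability of $\{s\lra\Ga_{i+1}\}$ is at least $m_i(\Ga_i\cup A)$. Hence,
by \eqref{greedy},
\[
u_{i+1}\ge u_i+\sum_k\delta_k\,\phi_{H_i}(x_k\lra g_i).
\]
The two factors in each summand depend on disjoint sets of weights. On
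taking expectations,
\[
\EE(u-u_{i+1})\le(1-\alpha)\,\EE(u-u_i),
\]
and \eqref{con1} follows.

We turn to \eqref{con2}, and fix the weights again. Let $e=yz$, and write
$y\sim z$ if $y$ and $z$ are connected when the wiring is taken into
account. By conditioning on the edges other than $e$, one has for any
wiring the standard identity
\begin{equation}\label{edge}
\phi(e)=\frac{w_e}{1+w_e}\Bigl\{\frac1q+\frac rq\,\phi(y\sim z)\Bigr\}.
\end{equation}
We couple $\om$ and $\om'$, with laws $\phi_G^\Ga$ and $\phi_G^\De$, as
follows. Explore, one edge at a time, the set $I$ of vertices joined to
$\De$ in $\om'$. Each examined edge is sampled in both configurations from
its conditional laws, in such a way that $\om\le\om'$. When this process
ends, all edges between $I$ and $V\sm I$ are closed in both
configurations. The two conditional laws on $G[V\sm I]$ are then the same
free measure, and we take $\om=\om'$ there.

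If $y\sim z$ in $\om'$ but not in $\om$, then $y,z\in I$, and at least one
of them is not joined to $\Ga$ in $\om$. By \eqref{edge},
\[
\phi_G^\De(e)-\phi_G^\Ga(e)\le\sum_{s\in\{y,z\}}
\bigl\{\phi_G^\De(s\lra\De)-\phi_G^\Ga(s\lra\Ga)\bigr\}.
\]
We average over the weights and apply \eqref{con1}.
\end{proof}

\section{Exponential mixing}\label{sec:mix}
Let $d\ge3$, and let the edges of $\ZZ^d$ have independent, identically
distributed weights in $[0,\infty)$. Write
$S(L,n)=[0,L-1]\times[-n,n]^{d-1}$. Following Pisztora \cite{Pis} in the
case of constant weights, and Wouts \cite{Wou} in general, we say that the
model \emph{percolates in slabs} if there exists $L\ge1$ such that
\begin{equation}\label{SP}
\inf_{n\ge1}\ \min_{x,y\in S(L,n)}\av_{S(L,n)}(x\lra y)>0 .
\end{equation}

\begin{thm}\label{mixthm}
Let $d\ge3$ and $1<q\le2$, and suppose that the model percolates in slabs.
There exist $C,c>0$ such that, for every edge $e$ incident to the origin,
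\[
\av^{\,1}_n(e)-\av^{\,0}_n(e)\le Ce^{-cn},\qquad n\ge1.
\]
\end{thm}

When $q=2$, the theorem applies to the random-cluster representations of
the dilute and random-bond Ising ferromagnets.

Theorem \ref{con} requires a wired set that meets many shells, and the
free measure has no wired set. We shall find such a set in an open cluster
near the bottom of a box, and use it to wire the top. The top is then used
to wire the remainder of the boundary.

We set up the geometry first. Let $L$ be as in \eqref{SP}, let $n\ge L$,
and put $J=\lfloor n/L\rfloor$. For $2n\le a\le3n$, define
\[
B(a,k)=[-a,k]\times[-k,k]^{d-1},\qquad G_a=B(a,2n).
\]
The \emph{base} of $G_a$ is its face $\{x_1=-a\}$, and its \emph{top} $T$ is
the face $\{x_1=2n\}$. Note that $G_{2n}=\La_{2n}$. We mark in the base the
points
\[
z_i=(-a,\ n+iL+1,\ 0,\dots,0),\qquad0\le i<J.
\]

\begin{lem}\label{face}
There exists $\alpha\in(0,1)$, independent of $n$ and $a$, such that the
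following holds. Let $\Ga$ be a subset of the base containing $N\ge1$ of
the marked points. Let $\De\supseteq\Ga$ be such that $\De\sm\Ga$ is
contained in the union of the other $2d-1$ faces of $G_a$. Then
\[
\av_{G_a}^{\De}(e)-\av_{G_a}^{\Ga}(e)\le2(1-\alpha)^N .
\]
\end{lem}

\begin{proof}
We apply Theorem \ref{con} in $G_a$ with $V_i=B(a,n+iL)$. The set
$V_{i+1}\sm V_i$ contains $z_i$. It is the union of $2d-1$ boxes, each of
which meets the uppermost one. Each box has one side of $L$ vertices, and
its other sides have between $2n+1$ and $5n+1$ vertices. It is therefore
the union of at most $3^{d-1}$ overlapping copies of $S(L,n)$. By
\eqref{SP}, comparison, and positive association, any two vertices of
$V_{i+1}\sm V_i$ are joined with $\av_{H_i}$-probability bounded away from
$0$.

Every $x\in\pd V_i$ has a neighbour in $V_{i+1}\sm V_i$. The edge between
them is open with probability at least $\EE\{w_e/(w_e+q)\}$, which is
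positive by \eqref{SP}. Thus there exists $\alpha$ such that $H_i$ is
$\alpha$-useful whenever $z_i\in\Ga$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mixthm}]
Apply Lemma \ref{face} with $a=2n$, with $\Ga$ the entire base, and with
$\De=\pd\La_{2n}$. After reflection in the plane $x_1=0$, this yields
\begin{equation}\label{step2}
\av^{\,1}_{2n}(e)-\av^{\,T}_{\La_{2n}}(e)\le2(1-\alpha)^J .
\end{equation}

We next compare $\av^{\,T}_{\La_{2n}}$ with the free measure on
$G=G_{2n+JL}$, which is a subgraph of $\La_{3n}$. For $a=2n+jL$ with
$0\le j<J$, let the \emph{layer} $E_a$ be the graph formed by the edges of
$G_{a+L}$ not in $G_a$. It comprises a copy of $S(L,2n)$ and the edges
joining this to the base of $G_a$. By \eqref{SP}, and after reducing
$\alpha$ if necessary,
\[
\av_{E_a}(z_i\lra z_0)\ge\alpha,\qquad0\le i<J,
\]
where the $z_i$ are the marked points of $G_a$. Call a configuration on
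$E_a$ a \emph{success} if at least $\frac12\alpha J$ of these points are
joined to $z_0$. A success has $\av_{E_a}$-probability at least
$\frac12\alpha$.

Given the weights, sample $\om$ from $\phi_G$ one layer at a time, from the
bottom upwards. The conditional law on each layer $E_a$ dominates
$\phi_{E_a}$. We may therefore sample at the same time configurations
$\eta_a\le\om|_{E_a}$ which, given the weights, are independent with laws
$\phi_{E_a}$. Stop at the first layer for which $\eta_a$ is a success, and
let $\Ga$ be the set of marked points joined to $z_0$ in $\eta_a$. The
probability that there is no success is at most $(1-\frac12\alpha)^J$.

When we stop at $a$, the conditional law of $\om$ on $G_a$ dominates
$\phi_{G_a}^\Ga$. Moreover, the event that we stop with given values of $a$
and $\Ga$ is independent of the weights in $G_a$. Conditional on this
event, $e$ is therefore open with probability at least
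$\av_{G_a}^{\Ga}(e)$. By Lemma \ref{face} with $\De=\Ga\cup T$, and by
comparison,
\[
\av_{G_a}^{\Ga}(e)+2(1-\alpha)^{\alpha J/2}
\ge\av_{G_a}^{\Ga\cup T}(e)\ge\av^{\,T}_{\La_{2n}}(e).
\]
It follows that
\begin{equation}\label{step1}
\av^{\,0}_{3n}(e)\ge\av_G(e)\ge\av^{\,T}_{\La_{2n}}(e)
-2(1-\alpha)^{\alpha J/2}-(1-\tfrac12\alpha)^J .
\end{equation}
The theorem follows from \eqref{step2} and \eqref{step1}, since
$\av^{\,1}_n(e)$ is non-increasing and $\av^{\,0}_n(e)$ is non-decreasing
in $n$.
\end{proof}

\section{Percolation in slabs}\label{sec:slab}
We return to constant weights, and display the parameter by writing
$\phi_{G,p}$.

\begin{thm}\label{slab}
Let $d\ge3$, $1<q\le2$, and $p>\pc$. The model percolates in slabs.
\end{thm}

The case $q=2$ is Bodineau's theorem \cite{Bod}, see also \cite{Sev}.
\emph{We assume for the rest of this section that $1<q<2$.} The proof
adapts to finite boxes the bisection argument used by Wu and Yang at the
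critical point, \cite[Section 4]{WY}. We quote two of their inequalities.

Let $N\ge1$, and call a cluster \emph{large} if it has at least $N$
vertices. Let $D(A,B)$ be the event that there exist two distinct large
clusters, one meeting $A$ and the other meeting $B$. Let $W(S)$ be the
event that no large cluster meets $S$.

\begin{thm}[{\cite[Theorem 1.2 and Lemma 2.1]{WY}}]\label{WY}
Let $1<q<2$ and $\kappa=\{(2-q)/500\}^2$. For any finite graph $G$ and any
sets $A,B,S$ of vertices,
\begin{align}
\phi_G\bigl(D(A,B)\cap W(S)\bigr)&\le\phi_G(D(A,B))\,\phi_G(W(S))^\kappa,
\label{WY1}\\
\phi_G(S\nlra A)&\le\phi_G^A(S\nlra A)^\kappa.\label{WY2}
\end{align}
\end{thm}

A large cluster meeting $S$ must differ from at least one of the two
clusters in the definition of $D(A,B)$. As noted in \cite{WY}, it follows
from \eqref{WY1} that, if $\phi_G(W(S))^\kappa\le\frac15$,
\begin{equation}\label{tri}
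\phi_G(D(A,B))\le\tfrac54\bigl\{\phi_G(D(A,S))+\phi_G(D(S,B))\bigr\}.
\end{equation}

Fix a box $K=\La_k$. We call a cluster \emph{$\ell$-dense at $z$} if it
meets $z+K$, and it meets $x+K$ for at least $\frac78$ of the vertices
$x\in z+\La_\ell$. The existence of such a cluster is an increasing event.

\begin{lem}\label{dense}
Let $0<p'<p''<1$. There exists $C=C(d,q,k,p',p'')$ such that the following
holds. Suppose that $R>k$, $\delta^\kappa\le\frac15$, and
$\phi_{\La_R,p'}(W(K))\le\delta$. Then, for $1\le\ell\le R$,
\[
\phi_{\La_{4R},p''}(\text{some cluster is $\ell$-dense at }0)
\ge1-9\delta-C\ell^{4/3}/N .
\]
\end{lem}

\begin{proof}
For $u\in[p',p'']$, write $P_u=\phi_{\La_{3R},u}$. By comparison,
\begin{equation}\label{void}
P_u(W(x+K))\le\delta,\qquad x\in\La_{2R}.
\end{equation}
Let $K_x=x+\La_{k+1}$ and $D_x=D(K_x,K_x)$. We show first, by counting
clusters in the manner of \cite{AKN,WY}, that there exists
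$u\in[p',p'']$ with
\begin{equation}\label{twoarm}
\sum_{x\in\La_{2R}}P_u(D_x)\le C_1R^d/N .
\end{equation}
Here and below, constants depend only on $d,q,k,p',p''$.

Let $Y$ be the sum of $\min\{|\mathcal C|/N,1\}$ over all clusters
$\mathcal C$. Then $Y$ is decreasing, and $0\le Y\le|\La_{3R}|/N$. Let $O_x$
be the event that every edge of $K_x$ is open, and let $Y^x$ be the value
of $Y$ after these edges have been declared open. Then $Y^x$ is decreasing,
$Y^x=Y$ on $O_x$, and $Y-Y^x\ge1_{D_x}$. By the FKG inequality,
\[
-\cov_u(Y,1_{O_x})\ge P_u(O_x)\,P_u(Y-Y^x)\ge c_1P_u(D_x).
\]
The function $\sum_{e\in K_x}\om(e)-1_{O_x}$ is increasing, so the left side
is at most $-\sum_{e\in K_x}\cov_u(Y,\om(e))$, a sum of non-negative terms.
Each edge lies in a bounded number of the $K_x$. By the Russo-type formula
(see \cite[Section 3]{GG}),
\[
-\frac d{du}P_u(Y)=-\frac1{u(1-u)}\sum_e\cov_u(Y,\om(e))
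\ge c_2\sum_{x\in\La_{2R}}P_u(D_x).
\]
We integrate over $[p',p'']$ to obtain \eqref{twoarm}, and we fix $u$
accordingly.

Choose $j$ with $\ell\le2^j<2\ell$. For $z\in\La_R$ and $v\in\La_\ell$, let
$x_i=z+\lfloor i2^{-j}v\rfloor$ for $0\le i\le2^j$, with integer parts taken
coordinatewise. These points lie in $\La_{2R}$, and $K_{x_i}$ contains both
$x_i+K$ and $x_{i+1}+K$. By \eqref{void}, we may apply \eqref{tri} through
$j$ rounds of bisection, to find that
\[
P_u\bigl(D(z+K,z+v+K)\bigr)\le(\tfrac54)^j\sum_{i<2^j}P_u(D_{x_i}).
\]
Sum over $z$ and use \eqref{twoarm}, noting that $\frac52<2^{4/3}$. There
exists thus $z\in\La_R$ for which the left side, averaged over
$v\in\La_\ell$, is at most $C_2\ell^{4/3}/N$.

Outside $W(z+K)$, choose a large cluster meeting $z+K$. If it fails to meet
$z+v+K$, then either $W(z+v+K)$ or $D(z+K,z+v+K)$ occurs. By \eqref{void}
and Markov's inequality, the probability that no cluster is $\ell$-dense at
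$z$ is at most $\delta+8(\delta+C_2\ell^{4/3}/N)$. Since $u\le p''$ and
$\La_{3R}\subseteq z+\La_{4R}$, the claim follows by comparison and
translation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{slab}]
Let $\pc<p_0<p_1<p_2<p$. Let $\delta>0$ satisfy
$(10\delta)^\kappa\le\frac15$; a further condition on $\delta$, depending
only on $d$, appears below. At $p_0$ there is $\phi^1$-almost surely an
infinite cluster, and we may choose $K$ such that
$\phi^1(K\nlra\infty)^\kappa\le\delta$. By comparison and \eqref{WY2},
\[
\phi_{\La_R,p_0}(K\nlra\pd\La_R)\le\delta,\qquad R>k .
\]
For large $R$, the hypothesis of Lemma \ref{dense} holds therefore at $p_0$
with $N=R/2$. We apply the lemma with $\ell=\lfloor R^{7/10}\rfloor$, for
which $\ell^{4/3}/N\to0$. An $\ell$-dense cluster has at least
$\frac78|\La_\ell|/|K|$ vertices, and this exceeds $R^2$ for large $R$
because $d\ge3$. Hence
\[
\phi_{\La_{4R},p_1}(K\text{ meets a cluster of at least $R^2$ vertices})
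\ge1-10\delta .
\]
We apply the lemma a second time, with $N=R^2$, with $4R$ and $10\delta$ in
place of $R$ and $\delta$, and with $\ell=4R$. For large $R$,
\begin{equation}\label{block}
\phi_{\La_{4\ell},p_2}(\text{some cluster is $\ell$-dense at }0)
\ge1-100\delta .
\end{equation}

It remains to join dense clusters together, and this is done by
sprinkling. Let $L=8\ell+1$, and let $S=[-4\ell,4\ell]\times[-n,n]^{d-1}$, a
translate of $S(L,n)$. We may assume that $n\ge4\ell$. Let $\om$ have law
$\phi_{S,p_2}$, and let $\zeta$ be an independent percolation with density
$\epsilon=(p-p_2)/q$. On any graph and with any wiring, the derivative of
$\phi(e)$ with respect to the parameter $u$ is at least
$\mathrm{var}(\om(e))/\{u(1-u)\}\ge1/q$. By sampling the edges in turn, we
deduce that $\phi_{S,p}$ dominates the law of $\om\vee\zeta$.

Call $z\in\{0\}\times\ell\ZZ^{d-1}$ a \emph{site} if
$z+\La_{4\ell}\subseteq S$. The sites form a cube of dimension $d-1\ge2$. A
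\emph{$z$-cluster} is a cluster of the restriction of $\om$ to
$z+\La_{4\ell}$ which is $\ell$-dense at $z$. Since a translate of $K$ meets
at most $|K|$ clusters, there are at most $2|K|$ $z$-clusters. We call $z$
\emph{good} if there exists a $z$-cluster and if, for each neighbouring
site $z'$, every $z$-cluster is joined to every $z'$-cluster by a
$\zeta$-open path in $z+\La_{4\ell}$.

For neighbouring sites $z,z'$, the boxes $z+\La_\ell$ and $z'+\La_\ell$
share at least half of their vertices. A $z$-cluster and a $z'$-cluster
both meet $x+K$ for at least $\frac14|\La_\ell|$ of the shared vertices $x$.
Among these translates we may find $c\ell^d$ disjoint ones, where
$c=c(d,k)>0$, and each is entirely $\zeta$-open with a probability not
depending on $\ell$. Take $R$ large. By \eqref{block} and comparison, $z$ is
good with probability at least $1-101\delta$, conditional on all edge-states
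outside $z+\La_{4\ell}$. Whether a site $z$ is good depends only on the
edges of $z+\La_{5\ell}$.

By \cite{LSS}, the good sites dominate an independent site percolation
whose density tends to $1$ as $\delta\to0$. We choose $\delta$ so small
that, by the Peierls argument, any two sites $z,z'$ are joined by a path of
good sites with probability bounded away from $0$, uniformly in $n$. In
this case, $z+\La_{4\ell}$ is joined to $z'+\La_{4\ell}$ in $\om\vee\zeta$.
Every vertex of $S$ lies in $z+\La_{5\ell}$ for some site $z$, and the
$\phi_{S,p}$-probability that all edges of $S\cap(z+\La_{5\ell})$ are open
is bounded away from $0$. Condition \eqref{SP} follows by the FKG
inequality.
\end{proof}

\section{The phase diagram}\label{sec:phase}
\begin{proof}[Proof of Theorem \ref{main}]
There is nothing to prove when $q=1$. The cases $p<\pc$ and $d=2$ follow
from \cite{DRT} and planar duality. When $d\ge3$, $1<q\le2$, and $p>\pc$,
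we combine Theorems \ref{mixthm} and \ref{slab}.
\end{proof}

The passage from mixing to analyticity has been made by Ott \cite{Ott} and
by D'Alimonte and Gassmann \cite{DG}. Their results now apply at every
non-critical point.

\begin{thm}\label{phase}
Let $d\ge2$ and $1\le q\le2$.
\begin{enumerate}
\item[\rm(i)] For every $p\in(0,1)$, there is a unique infinite-volume
random-cluster measure $\phi=\phi^0=\phi^1$.
\item[\rm(ii)] The pressure, the percolation probability $\theta$, and the
mean of every local function are real-analytic functions of $p$ on
$(0,\pc)\cup(\pc,1)$.
\item[\rm(iii)] For $p\ne\pc$, there exist $C,c>0$ such that
\[
0\le\phi(0\lra x)-\theta(p)^2\le Ce^{-c|x|},\qquad x\in\ZZ^d.
\]
\end{enumerate}
\end{thm}

\begin{proof}
The claims are known when $q=1$, when $d=2$, and when $p<\pc$; see
\cite{BDC,DG,DRT,DST,G}. Let $d\ge3$ and $1<q\le2$. We have $\theta(\pc)=0$
by \cite{ADS,WY}, and this implies uniqueness at $\pc$, see
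\cite[Chapter 5]{G}.

Let $p>\pc$ and $\lambda>1$. Under a monotone coupling of
$\phi^0_{\lambda n}$ and $\phi^1_{\lambda n}$, the probability of a
disagreement in $\La_n$ is at most the sum of the differences of the
edge-marginals there. By comparison and Theorem \ref{main},
\begin{equation}\label{tv}
d_{\mathrm{TV}}\bigl(\phi^1_{\lambda n}|_{\La_n},\,
\phi^0_{\lambda n}|_{\La_n}\bigr)\le Ce^{-cn},
\end{equation}
where the constants may depend on $\lambda$. This proves (i).

By Theorem \ref{slab}, $p$ lies strictly above the slab threshold.
Pisztora's theorem \cite[Theorem 3.1]{Pis} then gives local uniqueness:
under any boundary condition on $\La_{\lambda n}$, with probability at
least $1-Ce^{-cn}$, the box $\La_n$ contains a cluster meeting all its faces
and no other cluster of diameter $n/100$ or more. It is proved in \cite{DG}
that local uniqueness and \eqref{tv}, for all $\lambda>1$, imply that
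$\theta$ and the means of local functions are analytic near $p$. The
derivative of the pressure with respect to $\log\{p/(1-p)\}$ is $d\,\phi(e)$
in the normalization \eqref{rc}, and (ii) follows.

Since the infinite cluster is unique,
\[
\phi(0\lra x)-\theta^2=\cov\bigl(1_{\{0\lra\infty\}},1_{\{x\lra\infty\}}\bigr)
+\phi(0\lra x,\ 0\nlra\infty),
\]
and both terms are non-negative. Above the slab threshold,
$\phi(0\lra\pd\La_n,\ 0\nlra\infty)$ decays exponentially in $n$, see
\cite[Section 5.7]{G}. This bounds the second term. Let
$n=\lfloor\|x\|_\infty/4\rfloor$. At an exponentially small cost, we may
replace the events in the first term by $\{0\lra\pd\La_n\}$ and
$\{x\lra x+\pd\La_n\}$. The second of these depends only on edges outside
$\La_{2n}$, and so their covariance is at most the left side of \eqref{tv}
with $\lambda=2$. This proves (iii).
\end{proof}

\begin{thebibliography}{99}\small
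\bibitem{ADS} M. Aizenman, H. Duminil-Copin, V. Sidoravicius, Random
currents and continuity of Ising model's spontaneous magnetization,
\emph{Comm. Math. Phys.} 334 (2015).

\bibitem{AKN} M. Aizenman, H. Kesten, C. M. Newman, Uniqueness of the
infinite cluster and continuity of connectivity functions for short and
long range percolation, \emph{Comm. Math. Phys.} 111 (1987).

\bibitem{BDC} V. Beffara, H. Duminil-Copin, The self-dual point of the
two-dimensional random-cluster model is critical for $q\ge1$,
\emph{Probab. Theory Related Fields} 153 (2012).

\bibitem{Bod} T. Bodineau, Slab percolation for the Ising model,
\emph{Probab. Theory Related Fields} 132 (2005).

\bibitem{BGJ} B. Bollob\'as, G. R. Grimmett, S. Janson, The random-cluster
model on the complete graph, \emph{Probab. Theory Related Fields} 104
(1996).

\bibitem{CM} L. Chayes, J. Machta, Graphical representations and cluster
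algorithms II, \emph{Physica A} 254 (1998).

\bibitem{DG} L. D'Alimonte, L. Gassmann, Uniform analyticity of local
observables in FK-percolation and analyticity of the Ising spontaneous
magnetisation, arXiv:2604.18558 (2026).

\bibitem{DSS} J. Ding, J. Song, R. Sun, A new correlation inequality for
Ising models with external fields, \emph{Probab. Theory Related Fields}
186 (2023).

\bibitem{DGR} H. Duminil-Copin, S. Goswami, A. Raoufi, Exponential decay
of truncated correlations for the Ising model in any dimension for all but
the critical temperature, \emph{Comm. Math. Phys.} 374 (2020).

\bibitem{DRT} H. Duminil-Copin, A. Raoufi, V. Tassion, Sharp phase
transition for the random-cluster and Potts models via decision trees,
\emph{Ann. of Math.} 189 (2019).

\bibitem{DST} H. Duminil-Copin, V. Sidoravicius, V. Tassion, Continuity of
the phase transition for planar random-cluster and Potts models with
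$1\le q\le4$, \emph{Comm. Math. Phys.} 349 (2017).

\bibitem{GG} B. T. Graham, G. R. Grimmett, Influence and sharp-threshold
theorems for monotonic measures, \emph{Ann. Probab.} 34 (2006).

\bibitem{GHS} R. B. Griffiths, C. A. Hurst, S. Sherman, Concavity of
magnetization of an Ising ferromagnet in a positive external field,
\emph{J. Math. Phys.} 11 (1970).

\bibitem{G} G. R. Grimmett, \emph{The Random-Cluster Model}, Springer,
Berlin, 2006.

\bibitem{GPPS} T. S. Gunaratnam, C. Panagiotis, R. Panis, F. Severo,
Supercritical sharpness for Ising double random currents,
arXiv:2610.20583 (2026).

\bibitem{LSS} T. M. Liggett, R. H. Schonmann, A. M. Stacey, Domination by
product measures, \emph{Ann. Probab.} 25 (1997).

\bibitem{Ott} S. Ott, Weak mixing and analyticity of the pressure in the
Ising model, \emph{Comm. Math. Phys.} 377 (2020).

\bibitem{Pis} A. Pisztora, Surface order large deviations for Ising, Potts
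and percolation models, \emph{Probab. Theory Related Fields} 104 (1996).

\bibitem{Pre} C. J. Preston, An application of the GHS inequalities to
show the absence of phase transition for Ising spin systems,
\emph{Comm. Math. Phys.} 35 (1974).

\bibitem{Sev} F. Severo, Slab percolation for the Ising model revisited,
\emph{Electron. Commun. Probab.} 29 (2024).

\bibitem{Sha} L. S. Shapley, Cores of convex games, \emph{Internat. J. Game
Theory} 1 (1971).

\bibitem{Wou} M. Wouts, A coarse graining for the Fortuin--Kasteleyn
measure in random media, \emph{Stochastic Process. Appl.} 118 (2008).

\bibitem{WY} W. Wu, S. Yang, Continuity of the phase transition for the
random-cluster model with $1<q<2$, arXiv:2612.37386 (2026).
\end{thebibliography}
\end{document}
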